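# The central limit theorem for one-cut log-gases with β ≤ 2 at the optimal regularity H^{1/2}

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shcherbina proved the central limit theorem for linear eigenvalue statistics of orthogonally invariant matrix models with an even analytic potential and a $C^1$ test function. We prove it, with convergence of the variance, for all test functions of class $H^{1/2}$ near the spectrum, edges included. The result holds for all regular one-cut $C^3$ potentials and all $0<\beta\le2$. Conversely, the variance tends to infinity if the test function is not $H^{1/2}$ on the spectrum.

## 1. Results

Let $(\lambda_1,\dots,\lambda_n)\in\mathbb R^n$ have density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\,\exp\Big(-\frac{\beta n}2\sum_iV(\lambda_i)\Big).$$
The case $\beta=1$ is the orthogonally invariant matrix model. Write
$$X(f)=\sum_if(\lambda_i),\qquad X^\circ(f)=X(f)-\mathbb EX(f),\qquad f[x,y]=\frac{f(x)-f(y)}{x-y}.$$

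**Assumption (H).**

- $V$ is locally Hölder and $\liminf_{|x|\to\infty}V(x)/(2\log|x|)>1$.
- The equilibrium measure has support $\sigma=[-2,2]$ and density $\rho(x)\asymp\sqrt{4-x^2}$.
- The effective potential $V(x)-2\int\log|x-y|\rho(y)\,dy$ attains its minimum only on $\sigma$.
- $V$ is $C^3$ on the closure of a bounded open interval $I\supset\sigma$.

Conditions C1–C4 of [S1] imply (H). The limiting variance is
$$v(f)=\frac1{2\beta\pi^2}\iint_{\sigma^2}f[x,y]^2\,\frac{(4-xy)\,dx\,dy}{\sqrt{4-x^2}\sqrt{4-y^2}}=\frac1{2\beta}\sum_{k\ge1}kf_k^2,$$
where $f(2\cos\theta)=\sum_kf_k\cos k\theta$. It is comparable to the squared $H^{1/2}(-2,2)$ seminorm. Indeed, the weight in the integral is at least $1$, and the series is a multiple of the least Dirichlet energy of an extension of $f|_\sigma$ to $\mathbb C$.

### Previous results

Johansson [J] proved the CLT for polynomial $V$ and sufficiently smooth $f$. He conjectured that finiteness of $v(f)$ is the only regularity needed [J, Remark 2.5]. The best results I know are the following.

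- **General potentials.** Shcherbina [S1] treats $\beta=1$, even analytic $V$ and $f\in C^1$. For all $\beta>0$, Bekerman, Leblé and Serfaty [BLS] treat $V\in C^6$ and $f\in C^4$. See also [BG, S2, LLW].
- **GUE.** Sosoe and Wong [SW] reach bounded $H^{1/2}$ functions supported in the bulk. Kopel [K] treats the edges. Both use the determinantal structure.
- **GOE and Gaussian $\beta$-ensembles.** Landon and Sosoe [LS] treat $f\in H^{1/2+\varepsilon}$ supported in the bulk, for a class of Wigner matrices that includes the GOE. Zhang's 2026 preprint [Z] states the same for Gaussian $\beta$-ensembles.
- **The circle.** Gorbunov [G] reaches $H^{1/2}$ for the circular ensemble with $\beta\le2$.

### New results

Fix $m\ge0$ and put $|f|_{\rm out}=\sup_{x\notin I}(1+|x|)^{-m}|f(x)|$.

**Theorem 1.** Let $0<\beta\le2$ and assume (H). Let $f$ be real, with $f|_I\in H^{1/2}(I)$ and $|f|_{\rm out}<\infty$.

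(a) There are $C$ and $n_0$, independent of $f$, such that for $n\ge n_0$
$$\operatorname{Var}X(f)\le C\big(\|f\|_{H^{1/2}(I)}+|f|_{\rm out}\big)^2.$$

(b) $\operatorname{Var}X(f)\to v(f)$, and $X^\circ(f)$ converges in law to $\mathcal N(0,v(f))$.

**Theorem 2.** Let $0<\beta\le2$ and assume (H). If $f$ is real, $f|_I\in L^2(I)$ and $|f|_{\rm out}<\infty$, then
$$\liminf_{n\to\infty}\operatorname{Var}X(f)\ge v(f).$$
In particular, the variance tends to infinity if $f\notin H^{1/2}(-2,2)$.

Theorem 1 reaches the regularity conjectured by Johansson, for all $\beta\le 2$. It has no $\varepsilon$ loss, includes the edges, and allows general potentials. To my knowledge it is new even for the GOE. It covers unbounded functions such as $\log\log(e+|x-2|^{-1})$. Some condition just outside $\sigma$ is unavoidable, because eigenvalues leave $\sigma$ with non-vanishing probability while $v(\mathbf 1_\sigma)=0$.

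Section 9 shows that Theorem 1 fails for $\beta=4$. I do not settle the range $2<\beta<4$.

### Method

For $\beta\le2$ the particles are negatively dependent, so linear statistics and degenerate quadratic statistics have at most Poissonian variance. For the quadratic term of the loop equation, this crude bound is exactly of $H^{1/2}$ size. We invert the linear term around the exact finite-$n$ density, down to the local particle spacing. Below that scale the Poissonian bound suffices by itself.

## 2. Standard facts and a reduction

Let $\rho_n$ be the density of $\lambda_1$. Put $\mathcal H\phi(x)=\mathrm{p.v.}\int\phi(y)(x-y)^{-1}dy$, and let $\|\cdot\|$ be the norm of $H^{1/2}(\mathbb R)$. For real or complex $h$ put
$$S(h)=\big(\mathbb E|X^\circ(h)|^2\big)^{1/2}.$$
Constants $c,C>0$ do not depend on $n$, which is taken large. We use three standard facts.

**(F1)** The equilibrium measure is characterised by its effective potential being minimal on its support. In particular $V'=2\mathcal H\rho$ on $\sigma$. Moreover $\rho_n\to\rho$ weakly [AGZ, §2.6].

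**(F2)** For all $\varepsilon>0$ and $k\ge0$, we have $\int_{|x|\ge2+\varepsilon}(1+|x|)^k\rho_n\le e^{-cn}$. See [PS, Ch. 11], [BG, Prop. 2.1] and [AGZ, §2.6].

**(F3)** The Hardy–Littlewood maximal operator $\mathcal M$, the Hilbert transform and the Beurling transform are bounded on $L^2$ with an $A_2$ weight. The bounds depend only on the $A_2$ constant. The weights $|x|^{-\alpha}$ on $\mathbb R^k$ are $A_1$ for $0\le\alpha<k$. Sums and minima of $A_1$ weights are $A_1$, and $A_1$ weights and their reciprocals are $A_2$ [D, Ch. 7].

Define on $I$ the $C^1$ function
$$Q(E)=V'(E)^2-4\int V'[E,x]\rho(x)\,dx .$$
Let $g(z)=\int\rho(x)(z-x)^{-1}dx$. By (F1), $g(z)^2=\int V'(x)\rho(x)(z-x)^{-1}dx$. Letting $z\to E+i0$ gives $Q(E)=(V'(E)-2g(E+i0))^2$, that is,
$$Q=-4\pi^2\rho^2\ \text{ on }\sigma,\qquad Q=(V'-2\mathcal H\rho)^2\ \text{ off }\sigma. \tag{2.1}$$
Hence $\rho$ is $C^1$ on $(-2,2)$, and $\pm2$ are simple zeros of $Q$.

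**Changing the potential.** Put $I_\varepsilon=[-2-\varepsilon,2+\varepsilon]$. By (2.1) and (H), there is $\varepsilon\in(0,1/4)$ such that $I_{2\varepsilon}\subset I$ and $V'-2\mathcal H\rho$ has the sign of $x$ on $I_{2\varepsilon}\setminus\sigma$. Let $0\le\kappa\le1$ be smooth, equal to $1$ on $I_\varepsilon$ and supported in $I_{2\varepsilon}$. Define $W$ by
$$W(0)=V(0),\qquad W'=\kappa V'+(1-\kappa)Ax.$$
For large $A$, the function $W'-2\mathcal H\rho$ has the sign of $x$ everywhere off $\sigma$. So $W$ satisfies (H) with the same $\rho$. The two ensembles coincide when conditioned on $\Omega=\{\text{all }\lambda_i\in I_\varepsilon\}$.

In either ensemble, the conditional density of $\lambda_1$ at $x\in I$, given the other particles, is at most
$$Cn^3\,\mathbb P(|\lambda_1-x|\le1/n\mid\lambda_2,\dots,\lambda_n).$$
To see this, take an interval in $I$ of length $1/n$ containing $x$. On it the density is comparable to $|P|^\beta$, with $P$ a polynomial of degree $n-1$. By Markov's polynomial inequality, $|P|$ exceeds half its maximum there on a subinterval of length $cn^{-3}$.

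With (F2) this gives, for $N=\|f\|_{L^2(I)}+|f|_{\rm out}$,
$$\mathbb EX(f)^2\le Cn^5N^2,\qquad \mathbb E[X(f)^2\mathbf 1_{\Omega^c}]\le n^2\,\mathbb E[f(\lambda_1)^2\mathbf 1_{\Omega^c}]\le e^{-cn}N^2 .$$
Compare $X(f)$ under $V$ with $X(\kappa f)$ under $W$. Their variances differ by $O(e^{-cn}N^2)$. Their means, and their laws in total variation, differ by $o(1)$.

**We therefore assume from now on** that $V=W$, and that the function $f$ in Theorems 1 and 2 is supported in $[-5/2,5/2]$. Thus $V\in C^3(\mathbb R)$ is quadratic near $\pm\infty$, the derivatives $V''$ and $V'''$ are bounded, and $Q$ vanishes only at $\pm2$.

Fix $\chi\in C_c^\infty(-3,3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-5/2,5/2]$.

## 3. Negative dependence

In this section $n\ge2$ is arbitrary, and the law is any probability measure proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i\mu(d\lambda_i)$. Here $\mu$ has finite moments and a continuous, almost everywhere positive density. This class is stable under conditioning on one particle. Let $p_n$ be the density of $(\lambda_1,\lambda_2)$.

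For a bounded symmetric kernel $k$ put
$$k_1(x)=\int k(x,y)\rho_n(y)\,dy,\qquad \tilde k(x,y)=k(x,y)-k_1(x)-k_1(y)+\int k_1\rho_n,$$
and $U(k)=\sum_{i<j}\tilde k(\lambda_i,\lambda_j)$.

**Lemma 3.** Let $0<\beta\le2$.

(a) $\operatorname{Cov}(h(\lambda_1),h(\lambda_2))\le0$ for real $h\in L^2(\rho_n)$. Hence $S(h)^2\le n\int|h|^2\rho_n$, also for complex $h$.

(b) $\operatorname{Var}F\le n\,\mathbb E\operatorname{Var}(F\mid\lambda_2,\dots,\lambda_n)$ for symmetric $F\in L^2$.

(c) $p_n(x,y)\le2\rho_n(x)\rho_n(y)$.

(d) $\displaystyle\operatorname{Var}U(k)\le n\,\mathbb E\Big|\sum_{j\ge2}\tilde k(\lambda_1,\lambda_j)\Big|^2\le3n^2\iint|k|^2\rho_n\rho_n$.

Parts (a)–(c) are continuum versions of known properties of Lorentzian, or strongly log-concave, polynomials [BH, ALOV]. The proof of (a) is Oppenheim's trickle-down argument [O]. The title of [Z] already connects these polynomials with the present problem. I claim no novelty for (a)–(c).

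*Proof.* It suffices to treat real functions.

(a) We may take $h$ bounded. Let $n=2$ and $B(h_1,h_2)=\iint h_1(x)h_2(y)|x-y|^\beta d\mu\, d\mu$. We have $B(h,h)\le0$ whenever $\int h\,d\mu=0$. For $\beta=2$ this follows by expanding the square. For $\beta<2$ it follows from
$$|x|^\beta=c_\beta\int(1-\cos\xi x)|\xi|^{-1-\beta}d\xi.$$
So for any $h$ the quadratic $t\mapsto B(h-t,h-t)$ has a real root. Therefore $B(h,h)B(1,1)\le B(h,1)^2$, which is the claim.

For $n\ge3$, let $Ah(x)=\mathbb E[h(\lambda_2)\mid\lambda_1=x]$. This is a self-adjoint contraction of $L^2(\rho_n)$. Conditioning on $\lambda_3$ and using induction,
$$\langle h,Ah\rangle=\mathbb E\,h(\lambda_1)h(\lambda_2)\le\mathbb E\,(Ah(\lambda_3))^2=\langle h,A^2h\rangle .$$
So the spectrum of $A$ lies in $[-1,0]\cup\{1\}$. If $Ah=h$, then $h(\lambda_1)=h(\lambda_2)$ almost surely, so $h$ is constant. Hence $A\le0$ on the orthogonal complement of the constants.

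(b) The claim is trivial for one particle. Assume $\mathbb EF=0$ and put $h(x)=\mathbb E[F\mid\lambda_n=x]$. By (a),
$$n\int h^2\rho_n=\mathbb E[FX(h)]\le\Big(n\operatorname{Var}F\int h^2\rho_n\Big)^{1/2},$$
so $\int h^2\rho_n\le n^{-1}\operatorname{Var}F$. By induction,
$$\operatorname{Var}F=\mathbb E\operatorname{Var}(F\mid\lambda_n)+\int h^2\rho_n\le(n-1)\,\mathbb E\operatorname{Var}(F\mid\lambda_2,\dots,\lambda_n)+\frac{\operatorname{Var}F}n .$$
Rearranging gives (b).

(c) By (a), the continuous kernel $t(x,y)=\rho_n(x)\rho_n(y)-p_n(x,y)$ is positive semidefinite. Since $t(x,x)=\rho_n(x)^2$, we get $|t(x,y)|\le\rho_n(x)\rho_n(y)$.

(d) The first inequality follows from (b). For the second, condition on $\lambda_1=x$ and put $h=\tilde k(x,\cdot)$, so that $\int h\rho_n=0$. By (a) and (c), the conditional variance of $\sum_{j\ge2}h(\lambda_j)$ is at most $2(n-1)\int h^2\rho_n$.

The conditional mean is $-(n-1)\rho_n(x)^{-1}\int t(x,y)h(y)\,dy$. By Cauchy–Schwarz for the kernel $t$, its square is at most
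$$(n-1)^2\langle h,th\rangle\le(n-1)\int h^2\rho_n ,$$
where $\langle h,th\rangle=\iint t(y,y')h(y)h(y')\,dy\,dy'$. The last step uses
$$0\le\operatorname{Var}X(h)=n\int h^2\rho_n-n(n-1)\langle h,th\rangle.$$
Now integrate in $x$ and use $\iint\tilde k^2\rho_n\rho_n\le\iint k^2\rho_n\rho_n$. ∎

## 4. The loop equation

The use of loop equations in this problem goes back to [J]. For smooth $\psi$ that is bounded together with its derivatives, put
$$D(\psi)=X(\psi')+\beta\sum_{i<j}\psi[\lambda_i,\lambda_j]-\frac{\beta n}2X(V'\psi).$$
The joint density lies in $W^{1,1}$ and decays rapidly. Integration by parts therefore gives
$$\mathbb E[D(\psi)F]=-\mathbb E\sum_i\psi(\lambda_i)\partial_iF \tag{4.1}$$
for $F\in C^1$ with $F$ and $\nabla F$ polynomially bounded. In particular $\mathbb ED(\psi)=0$.

For real $\psi$, direct differentiation gives
$$\sum_i\psi(\lambda_i)\partial_iD(\psi)=D(\psi\psi')-X(\psi'^2)-\beta\sum_{i<j}\psi[\lambda_i,\lambda_j]^2-\frac{\beta n}2X(V''\psi^2).$$
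Define
$$N_n(\psi)^2=\iint|\psi[x,y]|^2\rho_n(x)\rho_n(y)\,dx\,dy+\int\Big(|\psi|^2+\frac{|\psi'|^2}n\Big)\rho_n .$$
Taking $F=D(\psi)$ in (4.1) and using Lemma 3(c), we get $\|D(\psi)\|_{L^2}\le CnN_n(\psi)$. This extends to complex $\psi$. Taking $F=X(h)$ then gives
$$\Big|\int\psi h'\rho_n\Big|\le n^{-1}\|D(\psi)\|_{L^2}\,S(h)\le CN_n(\psi)S(h). \tag{4.2}$$

Let
$$T_n\psi(x)=V'(x)\psi(x)-2\int\psi[x,y]\rho_n(y)\,dy,$$
and let $T$ be the same operator with $\rho$ in place of $\rho_n$. With $k(x,y)=\psi[x,y]$ we have
$$\frac{\beta n}2X(T_n\psi)=-D(\psi)+X(\psi')-\beta X(k_1)+\beta U(k)+\text{const}. \tag{4.3}$$
By the bound on $D(\psi)$ and Lemma 3(a),(d), each term on the right has standard deviation at most $CnN_n(\psi)$. Hence
$$S(T_n\psi)\le CN_n(\psi). \tag{4.4}$$

## 5. The Stieltjes transform and the one-point density

For $z=E+i\eta$ with $|E|\le5$ and $0<\eta\le1$, put
$$\psi_z(x)=\frac1{z-x},\qquad g_n(z)=\int\psi_z\rho_n,\qquad a(z)=V'(E)+i\eta V''(E),\qquad b_n=a-2g_n .$$
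Then $\psi_z'=\psi_z^2$ and $\psi_z[x,y]=\psi_z(x)\psi_z(y)$. Also
$$\eta\int|\psi_z|^2\rho_n=|\operatorname{Im}g_n|\le|b_n|+C\eta.$$
The operator $T_n$ acts on $\psi_z$ by
$$T_n\psi_z=b_n(z)\psi_z+q_z,\qquad q_z(x)=\frac{V'(x)-a(z)}{z-x}=-V''(E)+\frac{R(x)}{z-x}, \tag{5.1}$$
where $R(x)=V'(x)-V'(E)-V''(E)(x-E)$. Since $|R|\le C\min(|x-E|,|x-E|^2)$ and $|R'|\le C|x-E|$,
$$\|q_z\|_{C^1}:=\sup|q_z|+\sup|q_z'|\le C. \tag{5.2}$$

Let $Q_n$ be $Q$ with $\rho_n$ in place of $\rho$. By (F1), $Q_n\to Q$ in $C^1[-5,5]$. So $Q_n$ has exactly two zeros $e_\pm$ in $[-5,5]$, and $e_\pm\to\pm2$. Put
$$d(z)=\min_\pm|z-e_\pm|,\qquad w(E)=\big(d(E)+n^{-2/3}\big)^{1/2}.$$
Since the zeros of $Q$ are simple, $|Q_n(E)+i\eta Q_n'(E)|\asymp d(z)$ uniformly in $n$ and $z$.

**Lemma 4.** There are $\delta\in(0,1)$ and $K\ge1$ such that the following hold for $|E|\le5$ and $0<\eta\le\delta$.

(a) $|b_n(z)|+|\operatorname{Im}g_n(z)|\le C\big(\sqrt{d(z)}+(n\eta)^{-1}\big)$.

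(b) If $n\eta\sqrt{d(z)}\ge K$, then $|b_n(z)|\asymp\sqrt{d(z)}$.

(c) $\rho_n(E)\le Cw(E)$.

*Proof.* Use $\mathbb ED(\psi_z)=0$, and bound the variance of $X(\psi_z)$ by Lemma 3(a). This gives
$$g_n^2-ag_n-\int q_z\rho_n=O\Big(\frac{|\operatorname{Im}g_n|}{n\eta}\Big).$$
The function $r(x)=R(x)/(x-E)^2=\partial_E(V'[E,x])$ is bounded, and
$$q_z(x)=-V'[E,x]-i\eta\, r(x)-\eta^2r(x)\psi_z(x).$$
Consequently
$$a^2+4\int q_z\rho_n=Q_n(E)+i\eta Q_n'(E)+O\big(\eta^2+\eta^{3/2}|\operatorname{Im}g_n|^{1/2}\big).$$
Since $b_n^2=a^2+4(g_n^2-ag_n)$ and $\eta^{3/4}|b_n|^{1/2}\le\eta+|b_n|^2$, we obtain
$$\big|b_n^2-Q_n(E)-i\eta Q_n'(E)\big|\le C\eta^{3/4}(\eta+|b_n|^2)+C\,\frac{|b_n|+\eta}{n\eta}. \tag{5.3}$$

We have $\eta\le\min(d,\sqrt d)$. For small $\delta$ the first error term can be absorbed, leaving
$$|b_n|^2\le Cd+C\frac{|b_n|+\sqrt d}{n\eta},\qquad d\le C|b_n|^2+C\frac{|b_n|+\sqrt d}{n\eta}.$$
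The first inequality gives (a). The second then gives (b), for large $K$.

For (c), write $w=w(E)$ and take $\eta=1/(nw)\le n^{-2/3}$. Then $d(z)\le w^2$, so (a) gives $\int|\psi_z|^2\rho_n\le Cnw^2$. Also $|\psi_z|\le nw$ and $nw^2\ge1$. Hence $N_n(\psi_z)\le Cnw^2$.

Let $h=\tau\psi_z$, where $\tau$ increases smoothly from $0$ to $1$. By Lemma 3(a), $S(h)\le Cnw$. By (4.2),
$$\Big|\int\tau'\psi_z^2\rho_n\Big|\le Cn^2w^3+\int|\psi_z|^3\rho_n\le Cn^2w^3 .$$
Letting $\tau'$ tend to the Dirac mass at $E$ gives $n^2w^2\rho_n(E)\le Cn^2w^3$. ∎

## 6. From H^{1/2} to C¹

This is the main estimate.

**Proposition 5.** Let $f\in C_c^\infty(-3,3)$ be real with $\|f\|\le1$. There is a real $h\in C^1(\mathbb R)$, depending on $n$, such that $\|h\|_{C^1}\le C$ and $S(f-h)\le C$. The constant does not depend on $f$ or $n$.

*Proof.* Extend $f$ harmonically to both half-planes. Multiply by a smooth cutoff that is even in $\eta$, equals $1$ on $[-3,3]$, and is supported in $[-4,4]\times[-1,1]$. The result $F$ is Lipschitz and satisfies $\|\nabla F\|_{L^2}\le C$. The Cauchy–Pompeiu formula gives
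$$f=\operatorname{Re}\int_Bu(z)\psi_z\,d^2z,\qquad B=[-4,4]\times(0,1],$$
with $u=-\frac2\pi\bar\partial F$ and $\|u\|_{L^2}\le C$.

Split $B$ into
$$B_0=\{\eta>\delta\},\qquad B_1=\{\eta\le\delta,\ n\eta\sqrt d<K\},\qquad B_2=\{\eta\le\delta,\ n\eta\sqrt d\ge K\},$$
and put $f^{(j)}=\int_{B_j}u\psi_z\,d^2z$. Clearly $\|f^{(0)}\|_{C^1}\le C$.

We have
$$1/w\asymp\min\Big(n^{1/3},\sum_\pm|E-e_\pm|^{-1/2}\Big),\qquad 1/d\asymp\sum_\pm|z-e_\pm|^{-1}.$$
By (F3), $1/w$ is an $A_2$ weight on $\mathbb R$ and $d$ is an $A_2$ weight on $\mathbb C$, uniformly in $n$.

**Step 1: below the particle spacing.** Since $d(z)\ge\max(d(E),\eta)$, we have $\eta\le C/(nw(E))$ on $B_1$. For $\phi\in L^2[-5,5]$, the Poisson representation gives
$$\Big|\int\phi\psi_z\,dx\Big|\le\phi^*(E):=\mathcal M(\mathcal H\phi)(E)+\pi\mathcal M\phi(E).$$
By Cauchy–Schwarz and (F3),
$$\Big|\int f^{(1)}\phi\Big|^2\le\frac Cn\int\frac{(\phi^*)^2}w\le\frac Cn\int\frac{|\phi|^2}w .$$
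By duality, $n\int_{-5}^5|f^{(1)}|^2w\le C$. Outside $[-5,5]$ we have $|f^{(1)}|\le C$. Lemma 3(a), Lemma 4(c) and (F2) now give $S(f^{(1)})\le C$.

**Step 2: inverting $T_n$.** From here on, $u$ is restricted to $B_2$ and area integrals are over $B_2$. Put
$$\omega=u/b_n,\qquad\psi=\int\omega(z)\psi_z\,d^2z.$$
Since $\eta\ge c/n$ on $B_2$, the function $\psi$ is smooth with bounded derivatives. By Lemma 4(b) and Hölder's inequality,
$$\|\sqrt d\,\omega\|_{L^2}\le C,\qquad\|\omega\|_{L^1}\le C\|\omega\|_{L^{6/5}}\le C\|d^{-1/2}\|_{L^3(B)}\le C. \tag{6.1}$$
By (5.1), $f^{(2)}=T_n\psi-\int\omega q_z\,d^2z$. Set
$$h=\operatorname{Re}\Big(f^{(0)}-\int\omega q_z\,d^2z\Big).$$
Then $\|h\|_{C^1}\le C$ by (5.2), and $f-h=\operatorname{Re}(f^{(1)}+T_n\psi)$. By (4.4), it remains to prove $N_n(\psi)\le C$.

**Step 3: the first two terms of $N_n(\psi)$.** Let $\Gamma(z,\zeta)=\int\psi_z\overline{\psi_\zeta}\,\rho_n$. Then
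$$\int|\psi|^2\rho_n=\iint\omega(z)\overline{\omega(\zeta)}\,\Gamma,\qquad \iint|\psi[x,y]|^2\rho_n\rho_n=\iint\omega(z)\overline{\omega(\zeta)}\,\Gamma^2 .$$
Since $|a(z)-\overline{a(\zeta)}|\le C|z-\bar\zeta|$,
$$\Gamma=\frac{\overline{g_n(\zeta)}-g_n(z)}{z-\bar\zeta}=\Gamma_0+O(1),\qquad\Gamma_0=\frac{b_n(z)-\overline{b_n(\zeta)}}{2(z-\bar\zeta)} .$$
Thus $|\Gamma|+|\Gamma^2-\Gamma_0^2|\le C(1+|\Gamma_0|)$. The kernel $1/|z|$ is locally in $L^{3/2}$, so Young's inequality and (6.1) give
$$\iint|\omega(z)||\omega(\zeta)|(1+|\Gamma_0|)\le\|\omega\|_{L^1}^2+\iint\frac{|u(z)||\omega(\zeta)|}{|z-\zeta|}\le C.$$

For the remaining term put $\Pi\phi(z)=\int\overline{\phi(\zeta)}(z-\bar\zeta)^{-2}d^2\zeta$. Up to a constant, this is the Beurling transform of the reflection of $\bar\phi$ in the real axis. The weight $d$ is invariant under that reflection. Expanding the square gives
$$4\iint\omega(z)\overline{\omega(\zeta)}\,\Gamma_0^2=2\operatorname{Re}\int u\,b_n\,\Pi\omega-2\int u\,\Pi u .$$
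By (F3), $\|\Pi u\|_{L^2}\le C$ and
$$\|b_n\Pi\omega\|_{L^2}\le C\|\sqrt d\,\Pi\omega\|_{L^2}\le C\|\sqrt d\,\omega\|_{L^2}\le C.$$
So the first two terms of $N_n(\psi)^2$ are bounded.

**Step 4: the derivative term.** We claim that for every real $x$,
$$\int_{B_2}\frac{d^2z}{\eta\sqrt{d(z)}\,|z-x|^2}\le Cn. \tag{6.2}$$

Where $|z-x|\le d(z)/2$, we have $d(z)\asymp d(x)$, and so $\eta\ge\eta_0:=c/(n\sqrt{d(x)})$. Integrating first in $E$, this region contributes at most
$$Cd(x)^{-1/2}\int_{\eta_0}^\infty\eta^{-2}d\eta\le Cn.$$

Elsewhere the integrand is at most $4\eta^{-1}d^{-5/2}$. Use polar coordinates $z=e_\pm+se^{i\theta}$ about the nearer of $e_\pm$. On $B_2$ we have $\sin\theta\ge1/(ns^{3/2})$, so this region contributes at most
$$C\int_{n^{-2/3}}^\infty s^{-5/2}\log(2ns^{3/2})\,ds\le Cn.$$
This proves (6.2).

By Cauchy–Schwarz and (6.2),
$$|\psi'(x)|^2\le Cn\int|\omega|^2\sqrt d\,\frac{\eta}{|z-x|^2}\,d^2z.$$
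Integrate against $\rho_n$. Lemma 4(a) gives $|\operatorname{Im}g_n|\le C\sqrt d$ on $B_2$, so
$$\frac1n\int|\psi'|^2\rho_n\le C\|\sqrt d\,\omega\|_{L^2}^2\le C.$$
Hence $N_n(\psi)\le C$. ∎

## 7. Proof of Theorem 1

The limiting operator can be written
$$T\psi=(V'-2\mathcal H\rho)\psi+2\mathcal H(\psi\rho). \tag{7.1}$$
The coefficient $V'-2\mathcal H\rho$ vanishes exactly on $\sigma$.

**Lemma 6.** For every real $f\in H^{1/2}_{\rm loc}(\mathbb R)$ and $\varepsilon>0$, there are a real $\psi\in C_c^\infty(\mathbb R)$ and a constant $\gamma$ with $\|\chi(f-T\psi-\gamma)\|<\varepsilon$.

*Proof.* Suppose $\nu_0\in H^{-1/2}$ annihilates all the functions $\chi(T\psi+\gamma)$. By Hahn–Banach it suffices to show that $\nu=\chi\nu_0$ is zero.

Taking $\psi$ supported off $\sigma$ in (7.1) shows that $\nu$ is supported in $\sigma$. Taking $\psi$ supported in $(-2,2)$ shows that $\mathcal H\nu=0$ there. In both cases we use that the multiplier, $V'-2\mathcal H\rho$ or $\rho$, is $C^1$ and nonzero on the open set concerned.

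Since $\hat\nu$ is smooth and $\hat\nu(0)=0$, the formula $\hat G=\hat\nu/|\xi|$ defines $G\in H^{1/2}$. Its derivative is a multiple of $\mathcal H\nu$, so $G$ is constant on $(-2,2)$.

For $0<t<1$, the image $\nu_t$ of $\nu$ under $x\mapsto tx$ has mass zero and is supported inside $(-2,2)$. Thus $\langle\nu_t,G\rangle=0$. As $t\uparrow1$, $\nu_t\to\nu$ in $H^{-1/2}$. Hence $\int|\hat\nu|^2|\xi|^{-1}d\xi=0$, and $\nu=0$. ∎

For fixed $\psi\in C_c^\infty$, both $N_n(\psi)$ and $\sup|T_n\psi|$ are bounded in $n$. By (F1), $T_n\psi\to T\psi$ in $C^1[-3,3]$.

### Part (a)

Let
$$\Lambda_n=\sup\{S(f):f\in C_c^\infty(-3,3)\text{ real},\ \|f\|\le1\}.$$
This is finite, because $S(f)\le C\sqrt n\|f\|_{L^2}$ for $f$ supported in $[-3,3]$. By density, Lemma 3(a) and (F2), every real $f\in H^{1/2}_{\rm loc}$ satisfies
$$S(f)\le\Lambda_n\|\chi f\|+e^{-cn}\sup_{|x|>5/2}|f(x)|. \tag{7.2}$$

Let $C_0$ be the constant of Proposition 5. The set $\{\chi h:\|h\|_{C^1}\le C_0\}$ is precompact in $H^{1/2}$. By Lemma 6 there is a finite family $(\psi_j,\gamma_j)$, independent of $n$, such that each such real $h$ satisfies $\|\chi(h-T\psi_j-\gamma_j)\|\le1/4$ for some $j$.

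For large $n$ it follows that $\|\chi(h-T_n\psi_j-\gamma_j)\|\le1/2$. Then (4.4) and (7.2) give $S(h)\le C+\Lambda_n/2$. By Proposition 5,
$$\Lambda_n\le C+\Lambda_n/2.$$
So $\Lambda_n$ is bounded, which proves (a). By (7.2) we also have $S(h)\le C\|h\|_{C^1}$ for every $h$.

### Part (b)

First let $f=T\psi$ with $\psi\in C_c^\infty$ real, and let $k(x,y)=\psi[x,y]$. Fourier inversion gives
$$k(x,y)=\frac1{2\pi}\int_0^1\!\!\int\widehat{\psi'}(\xi)\,e^{is\xi x}e^{i(1-s)\xi y}\,d\xi\,ds.$$
Since $S(e^{i\xi\,\cdot})\le C(1+|\xi|)$, the variable $Z=\sup_x|X^\circ(k(x,\cdot))|$ is bounded in $L^2$. Moreover $|\sum_{j\ge2}\tilde k(\lambda_1,\lambda_j)|\le2Z+C$. The first inequality of Lemma 3(d) therefore gives $\operatorname{Var}U(k)\le Cn$.

By (7.2), $S(T_n\psi-f)\to0$. Hence (4.3) yields
$$X^\circ(f)+\frac2{\beta n}D(\psi)\longrightarrow0\quad\text{in }L^2. \tag{7.3}$$

Put $s^2=\frac2\beta\int\psi f'\rho$. By (F1) and Lemma 3(a), $\frac2{\beta n}X(\psi f')\to s^2$ in $L^2$. Taking $F=X^\circ(f)$ in (4.1) and using (7.3), we get $\operatorname{Var}X(f)\to s^2$.

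Taking $F=e^{itX^\circ(f)}$ instead, the characteristic function $\Phi_n$ of $X^\circ(f)$ satisfies
$$\Phi_n'(t)=-s^2t\,\Phi_n(t)+o(1)$$
locally uniformly in $t$. Hence $\Phi_n(t)\to e^{-s^2t^2/2}$.

To identify $s^2$, write $(\psi\rho)(2\cos\theta)=\sum_{k\ge1}c_k\sin k\theta$. Use (7.1) and the classical identity
$$\mathrm{p.v.}\int_0^\pi\frac{\sin k\varphi\,\sin\varphi}{\cos\theta-\cos\varphi}\,d\varphi=\pi\cos k\theta.$$
They give $f_k=2\pi c_k$. By Parseval's identity, $\int\psi f'\rho=\frac\pi2\sum kc_kf_k$. Thus
$$s^2=v(T\psi)=\frac{2\pi^2}\beta\sum_kkc_k^2 . \tag{7.4}$$

Now let $f\in H^{1/2}$ be supported in $[-5/2,5/2]$, and choose $\psi$ by Lemma 6. Then $\limsup_nS(f-T\psi)\le C\varepsilon$ by (7.2), and $v(f-T\psi)\le C\varepsilon^2$. Both $S$ and $\sqrt v$ are seminorms, and
$$|\mathbb Ee^{itX^\circ(f)}-\mathbb Ee^{itX^\circ(T\psi)}|\le|t|\,S(f-T\psi).$$
Letting $\varepsilon\to0$ proves (b). ∎

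## 8. Proof of Theorem 2

Pass to a subsequence along which $\operatorname{Var}X(f)\to L<\infty$. We must show $v(f)\le L$. Put
$$\|\psi\|_{(n)}^2=\|\psi\|^2+n^{-1}\|\psi'\|_{L^2}^2.$$

**Step 1: $\rho_n$ is a multiplier.** Let $\psi\in C_c^\infty(-2,2)$. Lemma 4(c) gives $N_n(\psi)\le C\|\psi\|_{(n)}$. For smooth $h$, Theorem 1(a) and Lemma 3(a) give
$$S(\chi h)\le C\min(\|h\|,\sqrt n\|h\|_{L^2}).$$
So (4.2) bounds $(\psi\rho_n)'$ both in $H^{-1/2}$ and in $L^2$. Also, (4.2) extends to compactly supported $h\in L^2$ after an integration by parts. We obtain
$$\|\psi\rho_n\|_{(n)}\le C\|\psi\|_{(n)},\qquad\Big|\int f\,(\psi\rho_n)'\Big|\le C\|\psi\|_{(n)}S(f). \tag{8.1}$$
By density, (8.1) holds for all $\psi\in H_0^1(-2,2)$.

**Step 2: $\rho_n\ge c_J>0$ on each compact interval $J\subset(-2,2)$.** Take $E\in J$ and $\eta=A/n$, with $A$ a large constant. By (5.3) and (2.1), $|\operatorname{Im}g_n(z)|\ge c$. This quantity is a Poisson integral of $\rho_n$, and $\rho_n\le C$ on $[-5,5]$. Hence there are $A'$ and $c'>0$, depending only on $J$, such that $\rho_n\ge c'$ at some point within $A'/n$ of $E$.

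Points have zero $H^{1/2}$ capacity. So there is a smooth bump, with arbitrarily small support and equal to $1$ near $0$, whose $H^{1/2}$ norm is at most $\varepsilon$. Applying (8.1) to its translate by $E$ gives, for large $n$,
$$\int_{|x-E|\le A'/n}|\rho_n'|^2\le Cn\varepsilon^2.$$
The oscillation of $\rho_n$ on this window is therefore at most $C\sqrt{A'}\,\varepsilon$. For small $\varepsilon$ we get $\rho_n(E)\ge c'/2$.

**Step 3: $f\in H^{1/2}_{\rm loc}(-2,2)$.** Let $\phi$ be smooth and supported in $J$, and put $\psi=\phi/\rho_n$. Since $\rho_n\asymp1$ on $J$, for all $x,y$ we have
$$|\psi(x)-\psi(y)|\le C_J\big(|\phi(x)-\phi(y)|+|(\phi\rho_n)(x)-(\phi\rho_n)(y)|\big).$$
The first bound in (8.1) gives $\|\psi\|_{(n)}\le C_J\|\phi\|_{(n)}$. The second gives, as $n\to\infty$,
$$\Big|\int f\phi'\Big|\le C_J\sqrt L\,\|\phi\|.$$
Thus $f'\in H^{-1/2}_{\rm loc}(-2,2)$, as required.

**Step 4: the sharp constant.** Fix a real $\psi\in C_c^\infty(-2,2)$. Put $\phi=\psi\rho$ and write $\phi(2\cos\theta)=\sum c_k\sin k\theta$. By (8.1) and (F1), $\psi\rho_n\to\phi$ weakly in $H^{1/2}$. By Step 3, $\int f(\psi\rho_n)'\to\int f\phi'$.

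By (7.3) and (7.4), $n^{-2}\mathbb ED(\psi)^2\to\frac{\beta\pi^2}2\sum kc_k^2$. The first inequality of (4.2) therefore gives
$$\Big|\int f\phi'\Big|^2\le L\,\frac{\beta\pi^2}2\sum_kkc_k^2 .$$
By approximation this holds for all $\phi\in C_c^1(-2,2)$.

The Riesz representation theorem provides numbers $F_k$ with $\sum kF_k^2\le2\beta L$ and
$$\int f\phi'=-\frac\pi2\sum_k kc_kF_k.$$
The right side equals $\int F\phi'$, where $F(2\cos\theta)=\sum F_k\cos k\theta$. So $f-F$ is constant on $(-2,2)$, and $v(f)=v(F)\le L$. ∎

## 9. A restriction on β is necessary

The following is the analogue on the line of an observation of Lambert [L] for the circular ensemble.

**Proposition 7.** For $\beta=4$ and $V=x^2/2$, there is $f\in H^{1/2}(\mathbb R)$ supported in $[-1,1]$ with $\sup_n\operatorname{Var}X(f)=\infty$.

*Proof.* The points $n\lambda_i/\pi$ converge in law to the symplectic sine process of unit density. For that process, the linear statistic of $h$ has variance $\int|\hat h(\xi)|^2s(\xi)\,d\xi$, where now $\hat h(\xi)=\int h(x)e^{-2\pi i\xi x}dx$. The form factor is [M]
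$$s(\xi)=\frac{|\xi|}2-\frac{|\xi|}4\log\big|1-|\xi|\big|\qquad(|\xi|\le2).$$

If the proposition were false, the uniform boundedness principle would give $S(f)\le C\|f\|$ for all $n$ and all $f$ supported in $[-1,1]$. Apply this to $f(x)=h(nx/\pi)$ with $h\in C_c^\infty$. Variance is lower semicontinuous under convergence in law, so
$$\int|\hat h|^2s\le C\int|\hat h|^2|\xi|$$
for all such $h$. This is impossible, because $s$ is unbounded near $|\xi|=1$. ∎
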